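\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem*{notations}{Notations}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EEE}{\mathcal{E}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\EMPH}[1]{\medskip\noindent\textit{#1}.}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title[Silent compressible flows]{Quasi-periodic solutions of the compressible Euler equations without acoustic radiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take a solution of the isentropic Euler equations in dimension $d\geq 2$ that is periodic or quasi-periodic in time, irrotational outside a bounded set, and decays at infinity as a flow of finite energy does. We prove that it is steady outside a ball, whatever its size and its frequencies. At small Mach number we deduce that a convex vortex or body in such a flow does not move, and that convex planar vortex patches are steady. In particular, Kirchhoff ellipses and the quasi-periodic patches near them have no slightly compressible counterpart. We also show that a subsonic rotor in $\RR^3$ that emits no sound is a body of revolution. The proof combines unique continuation from infinity, without a spectral gap, with a rigidity property of material surfaces in steady potential flows.
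\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
This paper concerns the isentropic Euler equations in space dimension $d\geq 2$:
\begin{equation}
\label{Euler}
\left\{
\begin{aligned}
&\partial_t\rho+\Div(\rho u)=0\\
&\partial_tu+u\cdot\nabla u+\nabla h=0,
\end{aligned}\right.
\end{equation}
where $\rho>0$ is the density, $u$ the velocity, $c=A\rho^{(\gamma-1)/2}$ the speed of sound ($A>0$, $\gamma>1$), and $h=c^2/(\gamma-1)$ the enthalpy. A solution is \emph{steady} on a set if $\partial_t(\rho,u)=0$ there.

An incompressible fluid has many recurrent motions with compactly supported vorticity. In the plane these include Kirchhoff's ellipses, the rotating patches of \cite{Burbea,HMV}, the leapfrogging patches of \cite{HHM}, and the quasi-periodic patches close to ellipses of Berti, Hassainia and Masmoudi \cite{BHM}. In these examples the velocity oscillates at every distance from the vortex.

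In a gas, such oscillations are expected to leave as sound. This is the basis of Lighthill's theory \cite{Lighthill}; see \cite{Howe,BrMo} for vortices and \cite{Gutin} for propellers. These works compute the radiated field by linearization or by expansion in the Mach number. They do not decide whether the radiation can cancel exactly, leaving a localized recurrent solution of \eqref{Euler}. Uniformly translating vortices, for instance, are found to survive compressibility \cite{MoPu}. We know of no earlier rigorous answer, even for periodic solutions. We study the question in the following class.

\begin{defi}
\label{D:silent}
A solution of \eqref{Euler} is \emph{silent} if, for some $R_0$, it is smooth on $\RR\times\{|x|>R_0\}$ and has the following properties there.
\begin{enumerate}
\item $\curl u=0$.
\item $(\rho,u)(t,x)=\mathcal{U}(\omega t,x)$, where $\mathcal{U}$ is smooth on $\TT^n\times\{|x|>R_0\}$, $n\geq 1$, and $\omega\in\RR^n$ has rationally independent coordinates.
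\item $(\rho,u)$ tends, as $|x|\to\infty$, to a constant state $(\bar\rho,\bar u)$ with $\bar\rho>0$ and $|\bar u|<c(\bar\rho)$, and for some $\delta\in(0,1)$,
\begin{equation}
\label{decay}
|\partial(\rho,u)|+|\partial^2(\rho,u)|\leq C|x|^{-\frac d2-\delta},\qquad \partial=(\partial_t,\nabla).
\end{equation}
\end{enumerate}
\end{defi}

Periodic solutions correspond to $n=1$. Allowing $\bar u\neq0$ covers motions that are recurrent in a translating frame. Condition \eqref{decay} is a pointwise form of finite energy. It holds for the velocities of the incompressible examples above, and it fails for a persistent sound wave, whose amplitude is $|x|^{-(d-1)/2}$. Nothing is assumed for $|x|\leq R_0$, where there may be vortices, shocks or moving bodies.

Our main result is:
\begin{theo}
\label{T:far}
Every silent solution of \eqref{Euler} is steady on $\RR\times\{|x|>R\}$ for some $R$.
\end{theo}

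There is no smallness assumption and no Diophantine condition on $\omega$.

At small Mach number the steady region reaches the vortex. We express this smallness by the bounds
\begin{equation}
\label{Mach}
|u|+(1+|x|)|\partial u|\leq\Lambda,\qquad c\geq c_*,
\end{equation}
with $c_*$ large compared to $\Lambda$. A smooth family $K(t)$, $t\in\RR$, of bounded open sets with smooth boundary is called \emph{material} if $(\rho,u)$ is smooth on $\{x\notin K(t)\}$, up to the boundary, and the normal velocity of $\partial K(t)$ is $u\cdot\mathbf n$. Thus $K(t)$ may be a vortex, or a deformable body with the slip condition.

\begin{theo}
\label{T:convex}
For each $\Lambda\geq1$ there is $c_*=c_*(\Lambda,\gamma,d)$ such that the following holds for every silent solution.
\begin{enumerate}
\item \label{I:ball} If the solution is smooth, irrotational and satisfies \eqref{Mach} for $|x|>\Lambda$, then it is steady for $|x|>\Lambda$.
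\item \label{I:convex} Let $K(t)$ be a material family of convex sets with positive curvature, whose support function has $C^3(\RR\times S^{d-1})$ norm at most $\Lambda$. If the solution is irrotational and satisfies \eqref{Mach} outside $K(t)$, then $K(t)$ does not depend on $t$, and the solution is steady outside it.
\item \label{I:patch} In \eqref{I:convex}, assume also that $d=2$ and that $K(t)$ is a vortex patch: the solution is continuous on $\RR\times\RR^2$, and in $K(t)$ it is smooth up to the boundary, satisfies \eqref{Mach}, and $\curl u=q\rho$ for a constant $q$. Then it is steady on $\RR\times\RR^2$.
\end{enumerate}
\end{theo}

The ratio $\curl u/\rho$ is transported by planar flows, so \eqref{I:patch} concerns the natural compressible version of a patch. It shows that noncircular ellipses and the patches of \cite{BHM} disappear at small positive Mach number.

Part \eqref{I:ball} applies to vortices of any shape. It implies that an incompressible flow whose velocity depends on time at large $|x|$ is not a pointwise limit of silent solutions as in \eqref{I:ball}, with $\Lambda$ fixed and $c\to\infty$. This covers, for example, leapfrogging.

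For rigid rotations, convexity and small Mach number can be replaced by subsonic flow. Let $\mathcal R_\theta$ be the rotation of $\RR^3$ by the angle $\theta$ around $e_3$.

\begin{theo}
\label{T:rotor}
Let $d=3$ and $\Omega\neq0$. Let $K$ be a bounded smooth open set with connected exterior, with $\overline K$ contained in a cylinder $\ZZZ=\{x_1^2+x_2^2<R^2\}$. Consider a silent solution for which $K(t)=\mathcal R_{\Omega t}K$ is material and which rotates with $K$:
$$\rho(t,\mathcal R_{\Omega t}x)=\rho(0,x),\qquad u(t,\mathcal R_{\Omega t}x)=\mathcal R_{\Omega t}u(0,x).$$
Assume that $u(0,\cdot)$ is a gradient outside $K$, and that $|u(0,x)-\Omega e_3\times x|<c(0,x)$ in $\ZZZ\setminus \overline K$. Then $K$ is invariant under all the rotations $\mathcal R_\theta$.
\end{theo}

We do not know whether Theorem \ref{T:convex}\,\eqref{I:convex} holds for nonconvex sets or at all subsonic speeds, nor whether quasi-periodicity can be dropped from Definition \ref{D:silent}.

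\medskip

Let us outline the proofs, which are assembled in Section \ref{S:proof}. Where the flow is irrotational, the Bernoulli function $w$ solves a linear wave equation whose coefficients depend on the solution, and $\partial w$ determines $\partial_t(\rho,u)$ (Section \ref{S:prelim}). Theorem \ref{T:far} says that $w$ vanishes near infinity.

This is proved in Section \ref{S:infinity}. There are two difficulties. The frequencies $k\cdot\omega$ accumulate at $0$, so Rellich's theorem is not uniform over them. The frequencies are also coupled through the principal part of the equation. We first show that each of the first two derivatives of $w$ gains one power of $|x|$, which turns the coupling into a perturbation. An estimate that is uniform in the frequency then gives decay of infinite order, and a Carleman estimate concludes.

The steady region is extended inward in Section \ref{S:Mach}. It remains to exclude a boundary that moves inside a steady flow, which is done in Section \ref{S:material}. If the potential is single-valued, it increases along the boundary particles and this is impossible. In the plane, with circulation, we use instead a convexity property of the travel time along streamlines.

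\medskip

We end with some related works. The closest result we know is that of Alexakis and Schlue \cite{AlSc}, who proved that time-periodic asymptotically flat solutions of the Einstein vacuum equations are stationary near infinity. The idea of applying unique continuation from infinity to the time derivative of the solution is found there. Our multipliers come from the theory of embedded eigenvalues \cite{Kato,FrHe}. For \eqref{Euler}, see \cite{Sideris} for the breakdown of compactly supported disturbances, \cite{Chae} for Liouville theorems on steady flows, and \cite{TeYo} for periodic sound waves in one dimension, which are not localized. Rigidity and flexibility of rotating incompressible flows are studied in \cite{GPSY,EFR}.

\begin{notations}
We write $r=|x|$, $D_t=\partial_t+u\cdot\nabla$ and $\Box=\Delta-\partial_t^2$. Repeated indices are summed from $0$ to $d$, with $\partial_0=\partial_t$. We set $G(\partial f,\partial g)=G^{ij}\partial_if\partial_jg$ and $m=\operatorname{diag}(-1,1,\ldots,1)$. A quasi-periodic function is identified with its profile on $\TT^n$, where $\partial_t$ is the derivative in the direction $\omega$.
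\end{notations}

\section{Preliminaries on the acoustic equation}
\label{S:prelim}
For a silent solution, define
$$w=h(\bar\rho)+\tfrac12|\bar u|^2-h(\rho)-\tfrac12|u|^2,$$
and let $Pv=\partial_i(G^{ij}\partial_jv)$, where
$$G(\partial v,\partial v)=\rho|\nabla v|^2-\rho c^{-2}(D_tv)^2.$$

\begin{lemma}
\label{L:acoustic}
On any open set where the solution is smooth and irrotational,
\begin{equation}
\label{eq_w}
\partial_tu=\nabla w,\qquad \partial_t\rho=-\rho c^{-2}D_tw,\qquad Pw=0.
\end{equation}
For large $r$, the mean of $w$ over $\TT^n$ is zero, and
\begin{gather}
\label{w1}
r^{-1}|w|+|\partial w|+|\partial^2w|\leq Cr^{-\frac d2-\delta},\\
\label{w2}
|P\partial_tw|\leq Cr^{-1-\delta}\left(|\partial^2w|+r^{-1}|\partial w|\right).
\end{gather}
\end{lemma}
\begin{proof}
The first identity is the momentum equation with $\curl u=0$. The second follows by differentiating the definition of $w$ in time, since $h'(\rho)=c^2/\rho$. Inserting both in the time derivative of the continuity equation gives $Pw=0$.

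The bound \eqref{w1} follows from \eqref{decay}, integrating from infinity to estimate $w$. The mean of $\nabla w=\partial_tu$ is zero and $w\to0$ at infinity, so the mean of $w$ is zero.

Finally, $P\partial_tw=-\partial_i(\partial_tG^{ij}\partial_jw)$. By \eqref{eq_w}, $\partial_tG$ is linear in $\partial w$, with coefficients that are smooth functions of $(\rho,u)$. Hence
$$|P\partial_tw|\leq C|\partial w|\,|\partial^2w|+C|\partial(\rho,u)|\,|\partial w|^2,$$
and \eqref{w2} follows because $d\geq2$.
\end{proof}

We will use two classical unique continuation theorems. The first says that a solution of a second order elliptic equation with smooth real coefficients, on a connected open set, is zero if it vanishes on an open subset \cite[Theorem 17.2.6]{Hormander}.

The second is H\"ormander's theorem \cite[Theorem 28.3.4]{Hormander}, which we state for the operator $D_t^2-c^2\Delta$ with smooth $u$ and $c>0$. Its null bicharacteristics, parametrized by $t$, are called \emph{rays}. They satisfy
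\begin{equation}
\label{rays}
x'=u+c\,e,\qquad |e|=1,\qquad |e'|\leq C(|\nabla u|+|\nabla c|).
\end{equation}

\begin{prop}
\label{P:Hormander}
Let $f$ be smooth near $(t_0,x_0)$. Assume that at this point $|D_tf|<c|\nabla f|$, and $\frac{d^2}{dt^2}f(t,x(t))>0$ for every ray through it. Let $U\in H^2_{\rm loc}$ be vector-valued and satisfy
\begin{equation}
\label{ineq}
|(D_t^2-c^2\Delta)U|\leq C(|U|+|\partial U|)
\end{equation}
near $(t_0,x_0)$. If $U=0$ where $f>f(t_0,x_0)$, then $U=0$ near $(t_0,x_0)$.
\end{prop}

Indeed, the level surface of $f$ is noncharacteristic and strongly pseudoconvex. The Carleman estimate behind the theorem \cite[Theorem 28.2.3]{Hormander} applies to each component of $U$ and absorbs the right-hand side of \eqref{ineq}.

\section{Properties of material boundaries}
\label{S:material}
In this section we prove that a material boundary cannot move in a steady potential flow.

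\begin{prop}
\label{P:material}
Let $K(t)$ be a material family, contained in a fixed ball, with $\partial K(t)$ of uniformly bounded area. Assume that $\curl u=0$ and $w=0$ on the outer side of $\partial K(t)$, and that one of the following holds.
\begin{enumerate}
\item \label{I:potential} On the outer side of $\partial K(t)$, $u=\nabla\phi$ with $\partial_t\phi=0$, and $\phi$ is uniformly bounded on $\partial K(t)$.
\item \label{I:plane} $d=2$ and $\sup|u|<\inf c$, both taken over all $t$ and all $x\in\partial K(t)$.
\end{enumerate}
Then $K(t)$ is independent of $t$.
\end{prop}

Since the origin of time is arbitrary, it suffices to prove that $u\cdot\mathbf n=0$ on $\partial K(0)$.

\subsection{The flux measure}
The vector field $D_t$ is tangent to the moving boundary. Its flow gives diffeomorphisms $X_t:\partial K(0)\to\partial K(t)$. Let $\beta=\iota_{\rho u}\,dx$ be the mass flux form.

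By \eqref{eq_w}, $\partial_t\beta=0$ and $d\beta=-\partial_t\rho\,dx=0$ at the boundary. Moreover $\iota_u\beta=0$. Cartan's formula shows that $X_t^*\beta$ does not depend on $t$. Hence $X_t$ maps the measure $\mu=\rho|u\cdot\mathbf n|\,dS$ on $\partial K(0)$ to the same measure on $\partial K(t)$.

Since $w=0$, the density is bounded. For a measurable $I\subset\partial K(0)$, H\"older's inequality gives
\begin{equation}
\label{Holder}
\int_I|u(t,X_t)|^2\,d\mu\geq\int_{X_t(I)}\rho|u\cdot\mathbf n|^3\,dS\geq\frac{\mu(I)^3}{C},
\end{equation}
with $C$ independent of $t$.

In case \eqref{I:potential}, the left-hand side of \eqref{Holder} is the derivative of the bounded function $t\mapsto\int_I\phi(t,X_t)\,d\mu$. Thus $\mu=0$, which proves this case.

\subsection{The planar case}
Assume \eqref{I:plane}. We argue by contradiction and take a compact arc $I\subset\partial K(0)$ on which $\beta\neq0$. Here $\beta=\rho u^\perp\cdot dx$ with $u^\perp=(-u_2,u_1)$. We parametrize $I$ by $\psi$, where $d\psi=\beta$.

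\EMPH{Step 1. Coordinates}
Let $X(t,\psi)=X_t(\psi)$, and regard $\rho$ and $u$ as functions on $\RR\times I$ by evaluating them at $(t,X)$. Then $\partial_tX=u$ and $\rho u^\perp\cdot dX=d\psi$. In particular $Q=|u|>0$.

Because $\partial_tu=0$ and $\curl u=0$ at the boundary, the form $u\cdot dX$ is closed. Let $\phi$ be a primitive, so that $\partial_t\phi=Q^2$.

The oscillation of $\phi(t,\cdot)$ on $I$ is at most $\sup Q$ times the length of $\partial K(t)$, so it is uniformly bounded. By \eqref{Holder}, the average $\bar\phi(t)$ of $\phi(t,\cdot)$ over $I$ satisfies $1/C\leq\bar\phi'\leq C$. It follows that $(\phi,\psi)\in\RR\times I$ are global coordinates, in which
\begin{equation}
\label{time}
\partial_\phi t=Q^{-2},\qquad \left|t(\phi,\psi)-\bar\phi^{-1}(\phi)\right|\leq C.
\end{equation}

\EMPH{Step 2. A convexity identity}
The relation $w=0$ defines $\rho$ as a function of $Q\in[0,\sup Q]$, with $d\rho/dQ=-\rho Q/c^2$. On this interval $\rho$ is bounded above and below, and $M=Q/c<1$.

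Write $u=Qe^{i\theta}$ in complex notation. Then $dX=Q^{-1}e^{i\theta}(d\phi+i\rho^{-1}d\psi)$. Expressing that this form is closed, we obtain Chaplygin's equations (see \cite{Bers}):
$$\theta_\phi=s_\psi,\qquad\theta_\psi=-k\,s_\phi,\qquad\text{where }\ ds=\frac{\rho}{Q}\,dQ,\quad k=\frac{1-M^2}{\rho^2}.$$
Hence $s_{\psi\psi}+(ks_\phi)_\phi=0$. Consider $f=Q^{-2}$ as a function of $s$. Then
$$f'=-\frac{2}{\rho Q^2},\qquad f''=\frac{2(2-M^2)}{\rho^2Q^2}\geq\frac{1}{CQ^2}.$$
Let $F(s)$ be the primitive of $kf'$ that vanishes when $Q=\sup Q$, so that $|F|\leq Cf$. The equation for $s$ gives
\begin{equation}
\label{convexity}
\partial_\psi^2\big(f(s)\big)+\partial_\phi^2\big(F(s)\big)=f''(s)\left(s_\psi^2+ks_\phi^2\right)\geq\frac{\theta_\phi^2}{CQ^2}.
\end{equation}

\EMPH{Step 3. Conclusion}
Fix a nonzero $\chi\geq0$, smooth and compactly supported in the interior of $I$. Fix $\zeta\in C_0^\infty((1,4))$, nonnegative and equal to $1$ on $[2,3]$. For $L\geq1$, multiply \eqref{convexity} by $\zeta(\phi/L)\chi(\psi)$ and integrate by parts.

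Since $f=\partial_\phi t$, the first term gives
$$-\frac1L\int\zeta'(\phi/L)\Big(\int t\,\chi''\,d\psi\Big)d\phi.$$
This is $O(1)$ by \eqref{time}, because $\int\chi''=0$. The second term is at most
$$\frac{C}{L^2}\int_I\int_L^{4L}\partial_\phi t\,d\phi\,d\psi\leq \frac CL.$$
Thus for each $L$ there is $\psi$ such that $\int_{2L}^{3L}Q^{-2}\theta_\phi^2\,d\phi\leq C$.

The corresponding curve $\phi\mapsto X$, $\phi\in[2L,3L]$, has arc length element $dl=d\phi/Q$ and curvature $\varkappa=Q\theta_\phi$. Its length $\ell$ is at least $L/C$, while $\int\varkappa^2\,dl\leq C$. But the curve lies in a fixed ball, so
$$\ell=\big[X\cdot X_l\big]-\int X\cdot X_{ll}\,dl\leq C+C\Big(\ell\int\varkappa^2\,dl\Big)^{1/2}.$$
This bounds $\ell$, a contradiction for large $L$. Proposition \ref{P:material} is proved.\qed

\section{Proof of the main results}
\label{S:proof}
We rely on two propositions, proved in Sections \ref{S:infinity} and \ref{S:Mach} respectively.

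\begin{prop}
\label{P:infinity}
Let $G$ be a real symmetric matrix and $w$ a real function, both smooth on $\TT^n\times\{r>R_0\}$. Let $P=\partial_iG^{ij}\partial_j$, and assume
\begin{equation}
\label{G}
|G-m|+r|\partial G|\leq Cr^{-\delta}.
\end{equation}
If $w$ has mean zero over $\TT^n$, $Pw=0$, and \eqref{w1}, \eqref{w2} hold, then $w=0$ for large $r$.
\end{prop}

\begin{prop}
\label{P:Mach}
For each $\Lambda\geq1$ there is $c_*>\Lambda$ with the following property. Let $a:\RR\to\RR^d$ be smooth with $|a|+|a'|+|a''|\leq\Lambda$, let $0\leq R\leq\Lambda$, and let $\EEE=\{|x-a(t)|>R\}$. Let $U\in H^2_{\rm loc}(\EEE)$ vanish for large $|x|$, uniformly in $t$. Assume that near each point of $\supp U\subset\EEE$, inequality \eqref{ineq} holds with smooth coefficients $(\rho,u)$ that satisfy \eqref{Euler} and \eqref{Mach} at that point. Then $U=0$.
\end{prop}

\subsection{Steadiness near infinity}
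We prove Theorem \ref{T:far}. Let $\bar G$ be the limit of $G$ at infinity. Since $|\bar u|<c(\bar\rho)$, the form $\bar G(\tau,\xi)$ is positive definite on $\{\tau=0\}$. Completing the square,
$$\bar G(\tau,\xi)=|B(\xi+\tau b)|^2-\kappa^2\tau^2,$$
with $B$ invertible, $b\in\RR^d$ and $\kappa>0$.

In the variables $t'=(t-b\cdot x)/\kappa$ and $x'=(B^{T})^{-1}x$, the form $\bar G$ becomes $m$. This change preserves the divergence form of $P$, quasi-periodicity, the mean, and the bounds \eqref{w1}, \eqref{w2}. Moreover \eqref{G} follows from \eqref{decay}.

By Lemma \ref{L:acoustic} and Proposition \ref{P:infinity}, $w=0$ for large $|x|$. By \eqref{eq_w}, the solution is steady there.\qed

\subsection{Convex boundaries}
We prove parts \eqref{I:ball} and \eqref{I:convex} of Theorem \ref{T:convex}. The principal part of $P$ is $-\rho c^{-2}(D_t^2-c^2\Delta)$, so $w$ satisfies \eqref{ineq} locally in the irrotational region. We have just seen that $w$ vanishes for large $|x|$. Part \eqref{I:ball} is then Proposition \ref{P:Mach} with $a=0$.

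For \eqref{I:convex}, let $H(t,\xi)$ be the support function, homogeneous of degree $1$ in $\xi$. For $R=C\Lambda$, with $C=C(d)$ large, the function $R|\xi|-H(t,\xi)$ is convex in $\xi$. It therefore lies above its tangent plane at any $e\in S^{d-1}$:
$$H(t,\xi)\leq R|\xi|+a_e(t)\cdot\xi,\qquad a_e(t)=\nabla_\xi H(t,e)-Re.$$
In other words, $K(t)$ is contained in the ball of center $a_e(t)$ and radius $R$. This ball is tangent to $\partial K(t)$ at the point with outer normal $e$.

The $C^2$ norm of $a_e$ is at most $C\Lambda$. Proposition \ref{P:Mach}, with $C\Lambda$ in place of $\Lambda$, shows that $w=0$ outside this moving ball. Every $x\notin\overline{K(t)}$ lies outside one of these balls: take for $e$ the normal at the point of $\partial K(t)$ nearest to $x$. Hence $w=0$ outside $K(t)$, and the solution is steady there.

The sets $K(t)$ lie in $\{|x|\leq\Lambda\}$ and have bounded perimeter. If $d=2$, Proposition \ref{P:material}\,\eqref{I:plane} shows that $K(t)$ is constant.

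If $d\geq3$, the exterior of $K(t)$ is simply connected. Let $\phi$ be the potential of $u$ that vanishes at a fixed point $x_0$ with $|x_0|=2\Lambda$. Then $\nabla\partial_t\phi=0$, so $\partial_t\phi=0$. Any point of $\partial K(t)$ can be joined to $x_0$ outside $K(t)$ by a path of length at most $C\Lambda$, so $\phi$ is bounded on $\partial K(t)$. Proposition \ref{P:material}\,\eqref{I:potential} concludes the proof.\qed

\subsection{Vortex patches}
We prove part \eqref{I:patch}. We now know that $K(t)=K$ is fixed. In $\RR\times K$, let $U=(\dot h,\dot u)=\partial_t(h,u)$. Differentiating \eqref{Euler} and the relation $\curl u=q\rho$ in time, we get
\begin{equation}
\label{system}
D_t\dot h+c^2\Div\dot u=O(U),\qquad D_t\dot u+\nabla\dot h=O(U),\qquad\curl\dot u=O(U).
\end{equation}
Here $O(U)$ denotes linear expressions in $U$ with coefficients smooth up to the boundary. Apply $D_t$ to the first two equations, and use that $\Delta\dot u-\nabla\Div\dot u$ is a first derivative of $\curl\dot u$. This shows that $U$ satisfies \eqref{ineq} locally in $\RR\times\overline K$.

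The solution is continuous, and steady outside $K$. So $U$ and its tangential derivatives, including $D_tU$, vanish on $\RR\times\partial K$. By \eqref{system}, $\nabla\dot h$, $\Div\dot u$ and $\curl\dot u$ vanish there too, and hence so does $\partial U$.

The extension of $U$ by zero is thus in $H^2_{\rm loc}$. It satisfies \eqref{ineq}, where near $\partial K$ we use any smooth extension of the interior coefficients. Proposition \ref{P:Mach} with $a=0$ and $R=0$ gives $U=0$.\qed

\subsection{Rotors}
We prove Theorem \ref{T:rotor}. Let $V=u-\Omega e_3\times x$. Every scalar $g$ that rotates with the solution satisfies $\partial_tg=-\Div(g\,\Omega e_3\times x)$ and $D_tg=V\cdot\nabla g$. At $t=0$, the equation $Pw=0$ therefore reads
$$\Div\left(\rho\nabla w-\rho c^{-2}(V\cdot\nabla w)V\right)=0.$$
This equation is elliptic in $\ZZZ\setminus\overline K$. That set is connected, since $\overline K$ is a compact subset of $\ZZZ$ with connected complement.

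By the proof of Theorem \ref{T:far}, $w=0$ at the points of $\ZZZ$ with $|x_3|$ large. By elliptic unique continuation and rotation, $w=0$ in $\ZZZ\setminus K(t)$ for all $t$.

Normalize the potential $\phi$ of $u$ to vanish at a fixed distant point of the axis. Then $\nabla\partial_t\phi=0$ in $\ZZZ\setminus K(t)$, so $\partial_t\phi=0$ there. Also $\phi$ is bounded on $\partial K(t)$, by periodicity. By Proposition \ref{P:material}\,\eqref{I:potential}, $\mathcal R_{\Omega t}K$ does not depend on $t$.\qed

\section{Vanishing near infinity by multiplier estimates}
\label{S:infinity}
This section contains the proof of Proposition \ref{P:infinity}. Integrals are over $\TT^n\times\RR^d$ unless otherwise indicated. We denote by $\chi$ a smooth radial function equal to $0$ for $r\leq R$ and to $1$ for $r\geq2R$, where $R>R_0+1$ is large and may change from one step to the next. We let
$$\|f\|_\sigma^2=\int_{r>R_0+1}r^{2\sigma-d}|f|^2.$$

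Let $X=X^i\partial_i$ be a vector field, $b$ a function, and $v$ a smooth function supported in $\{r\geq R\}$. Integration by parts gives
\begin{multline}
\label{multiplier}
-\int Pv\,(Xv+bv)=\int G^{ij}\partial_iX^l\,\partial_jv\,\partial_lv-\frac12\int(XG^{ij})\,\partial_iv\,\partial_jv\\
+\int\Big(b-\frac12\partial_iX^i\Big)G(\partial v,\partial v)+\int v\,G(\partial b,\partial v).
\end{multline}
In all our applications $|X|\leq Cr$, $|b|\leq C$, and $\partial v$ and $v/r$ are in $L^2$. The boundary terms at infinity then tend to $0$ along a sequence of spheres.

\subsection{Each derivative gains one power}
\begin{lemma}
\label{L:derivatives}
If $\sigma\geq\frac d2-1$ and $\|w\|_\sigma<\infty$, then $\|\partial w\|_{\sigma+1}+\|\partial^2w\|_{\sigma+2}<\infty$.
\end{lemma}
\begin{proof}
\EMPH{Step 1. A virial estimate}
For $N\geq0$ and $\eta\in(0,1)$, let $\Theta=\big(r/(1+\eta r)\big)^N$. This function is bounded, and
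$$0\leq r\Theta'\leq N\Theta,\qquad r^2|\Theta''|\leq C_N\Theta.$$
Take $X=\Theta\,x\cdot\nabla$ and $b=\frac12\partial_iX^i-\frac12\Theta$ in \eqref{multiplier}. For $G=m$, the first three integrands on the right add up to
$$\Theta|\nabla v|^2+r\Theta'(\partial_rv)^2-\tfrac12\Theta\left(|\nabla v|^2-(\partial_tv)^2\right)\geq\tfrac12\Theta|\partial v|^2.$$
By \eqref{G}, the remaining terms are at most $C_N\Theta\left(r^{-\delta}|\partial v|^2+r^{-1}|v||\partial v|\right)$. If $R$ is large, depending on $N$ but not on $\eta$, the Cauchy--Schwarz inequality gives
\begin{equation}
\label{virial}
\int\Theta|\partial v|^2\leq C_N\int\Theta\left(r^{-2}v^2+r^2|Pv|^2\right).
\end{equation}

\EMPH{Step 2. First derivatives}
By \eqref{w1} we may apply \eqref{virial} to $v=\chi w$, for which $Pv$ has compact support. Taking $N=2\sigma+2-d$ and letting $\eta\to0$, we obtain $\|\partial w\|_{\sigma+1}<\infty$.

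\EMPH{Step 3. Second derivatives}
Take $N=2\sigma+4-d$ and let
$$J=\int\Theta\chi^2|\partial^2w|^2,$$
which is finite by \eqref{w1}. Below, $C'$ denotes constants that may depend on $R$, $w$ and $\|\partial w\|_{\sigma+1}$, but not on $\eta$. By \eqref{virial} with $v=\chi\partial_tw$, and by \eqref{w2},
$$\int\Theta\chi^2|\partial\partial_tw|^2\leq C_NR^{-2\delta}J+C'.$$
The equation $Pw=0$ implies
\begin{equation}
\label{box}
|\Box w|\leq Cr^{-\delta}\left(|\partial^2w|+r^{-1}|\partial w|\right).
\end{equation}
Two integrations by parts in $x$ give
$$\int\Theta\chi^2|\nabla^2w|^2\leq2\int\Theta\chi^2|\Delta w|^2+C'.$$
Combining these three bounds, $J\leq C_NR^{-2\delta}J+C'$. Choose $R$ large and let $\eta\to0$.
\end{proof}

\subsection{Decay of infinite order}
\begin{lemma}
\label{L:decay}
For every $\sigma$, $\|w\|_\sigma+\|\partial w\|_\sigma<\infty$.
\end{lemma}
\begin{proof}
By \eqref{w1}, $\|w\|_\sigma<\infty$ for $\sigma=\frac d2-1+\frac\delta2$. In view of Lemma \ref{L:derivatives}, it suffices to prove the following. If $\sigma\geq\frac d2-1$ and $\|w\|_\sigma<\infty$, then $\|w\|_{\sigma'}<\infty$ for any non-integer $\sigma'\in[\sigma+\frac\delta2,\sigma+\delta]$.

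Let $v=\chi w$. By Lemma \ref{L:derivatives} and \eqref{box}, $\|\Box v\|_{\sigma'+2}<\infty$. Expand $v$ in Fourier series on $\TT^n$ and in spherical harmonics. Let $v_*(r)$ be one coefficient, with Fourier index $k$ and degree $\ell$. It vanishes if $k=0$, since $w$ has mean zero. Otherwise $\lambda=k\cdot\omega\neq0$.

Set $y=\log r$ and $Y(y)=r^{\sigma'}v_*(r)$. Then
\begin{equation}
\label{ODE}
Y''-2sY'+(s^2-\nu^2)Y+\lambda^2e^{2y}Y=F,
\end{equation}
where
$$s=\sigma'-\tfrac{d-2}2>0,\qquad\nu=\ell+\tfrac{d-2}{2},$$
and $F$ is the corresponding coefficient of $r^{\sigma'+2}\Box v$.

We know that $\|\partial_t^2v\|_{\sigma+2}$ and $\|\nabla\partial_tv\|_{\sigma+2}$ are finite. Since $\lambda\neq0$ and $\sigma'+1\leq\sigma+2$, the functions $Y$, $Y'$ and $e^yY$ belong to $L^2(\RR)$. This qualitative information justifies the next two integrations by parts.

Multiplying \eqref{ODE} by $-\overline{Y'}$ and taking the real part,
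$$2s\|Y'\|_{L^2}^2+\lambda^2\|e^yY\|^2_{L^2}\leq\|F\|_{L^2}\|Y'\|_{L^2}.$$
Hence $\|Y'\|_{L^2}^2+\lambda^2\|e^yY\|_{L^2}^2\leq C\|F\|_{L^2}^2$. Multiplying \eqref{ODE} by $\overline Y$, we then get
$$|s^2-\nu^2|\,\|Y\|_{L^2}^2\leq\|F\|_{L^2}\|Y\|_{L^2}+C\|F\|_{L^2}^2.$$
As $\sigma'$ is not an integer, $|s^2-\nu^2|$ has a positive lower bound independent of $\ell$. Thus $\|Y\|_{L^2}\leq C\|F\|_{L^2}$, with $C$ independent of $k$ and $\ell$. Parseval's identity gives $\|v\|_{\sigma'}<\infty$.
\end{proof}

\subsection{End of the proof}
Let $\tau\geq1$, and let $\varphi$ be a radial function with $r\varphi'=\tau(1-r^{-\delta/2})$. All constants in this subsection, as well as the choice of $R$, are independent of $\tau$. For $r\geq R$,
\begin{equation}
\label{weight}
\frac\tau2\leq r\varphi'\leq\tau,\qquad(r\varphi')'\geq\frac\delta2r^{-\delta/2}\varphi',\qquad r|\varphi''|\leq C\varphi'.
\end{equation}
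Let
$$v=e^\varphi\chi w,\qquad F=e^\varphi P(\chi w).$$
By Lemma \ref{L:decay}, $v$ and $\partial v$ are square integrable against any power of $r$. The function $F$ is supported in $\{R\leq r\leq2R\}$.

Define
$$X^i=\sum_{j=1}^dG^{ij}x_j,\qquad b_1=r^{-3\delta/4},\qquad Mv=Xv+\Big(\frac d2-1+b_1\Big)v,$$
and set $g=\varphi'/r$ and $W=G(\partial\varphi,\partial\varphi)$. Then $G(\partial\varphi,\partial v)=gXv$. By \eqref{G},
$$P\varphi=g\,\partial_iX^i+Xg=g\left(d-2+O(r^{-\delta/2})\right).$$
Consequently,
$$F=Pv+Wv-2gXv-(P\varphi)v=Pv+Wv-2gMv+O(r^{-\delta/2})\,gv.$$
Multiply by $-Mv$ and use the term $2g(Mv)^2$ to absorb the cross terms. This gives
\begin{equation}
\label{C1}
-\int(Pv+Wv)Mv\leq C\int\left(g^{-1}F^2+r^{-\delta}gv^2\right).
\end{equation}

We next bound the left-hand side from below. By \eqref{multiplier} and \eqref{G}, for large $R$,
\begin{multline}
\label{C2}
-\int Pv\,Mv\geq\int\Big((1-b_1)(\partial_tv)^2+b_1|\nabla v|^2-Cr^{-\delta}|\partial v|^2-\frac{Cb_1}{r}|v||\partial v|\Big)\\
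\geq-C\int b_1r^{-2}v^2.
\end{multline}
Moreover,
$$W=\varphi'^2\left(1+O(r^{-\delta})\right),\qquad XW=2r\varphi'\varphi''+O(r^{-\delta})\varphi'^2.$$
Integrating by parts and using \eqref{weight}, we obtain, again for large $R$,
\begin{multline}
\label{C3}
-\int Wv\,Mv=\int\left(\varphi'(r\varphi')'-b_1\varphi'^2+O(r^{-\delta})\varphi'^2\right)v^2\\
\geq\frac{\delta\tau^2}{16}\int r^{-2-\delta/2}v^2.
\end{multline}
Since $\frac12\tau r^{-2}\leq g\leq\tau r^{-2}$, the estimates \eqref{C1}, \eqref{C2} and \eqref{C3} imply, for all large $\tau$,
$$\int r^{-2-\delta/2}v^2\leq C\int r^2F^2.$$
As $\varphi$ is increasing, this yields
$$\int_{r>3R}r^{-2-\delta/2}w^2\leq Ce^{2\varphi(2R)-2\varphi(3R)}\leq C(2/3)^\tau.$$
Letting $\tau\to\infty$, we conclude that $w=0$ for $r>3R$. This proves Proposition \ref{P:infinity}.\qed

\section{Unique continuation at small Mach number}
\label{S:Mach}
In this section we prove Proposition \ref{P:Mach}. The constants $C$ depend only on $\Lambda$, $\gamma$ and $d$.

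\EMPH{Step 1. Rays are almost straight}
By \eqref{Euler},
$$2c\nabla c=-(\gamma-1)D_tu,\qquad 2D_tc=-(\gamma-1)c\Div u.$$
At a point where \eqref{Mach} holds with $c_*\geq1$, we therefore have
$$|\partial u|+|\nabla c|\leq\frac{C}{1+|x|},\qquad|D_tc|\leq\frac{Cc}{1+|x|}.$$
The time derivative along a ray is $D_t+c\,e\cdot\nabla$. By \eqref{rays}, every ray through such a point satisfies there
\begin{equation}
\label{acceleration}
|x'|\geq c-\Lambda,\qquad|x''|\leq\frac{Cc}{1+|x|}.
\end{equation}

\EMPH{Step 2. A maximum principle}
We show that $U=0$, for any value of $R\geq0$, under the additional assumption
\begin{equation}
\label{extra}
|x-a(t)|\,|a''(t)|\leq3\Lambda^2\quad\text{on }\supp U.
\end{equation}
Suppose that $U\neq0$, and let $S\in(R^2,\infty)$ be the supremum of $|x-a(t)|^2$ on $\supp U$. Let
$$f=|x-a(t)|^2-\eps t^2,\qquad0<\eps<\tfrac12.$$
For small $\eps$, the set $\supp U\cap\{f\geq\frac12(S+R^2)\}$ is a nonempty compact subset of $\EEE$. Hence $f$ attains its maximum over $\supp U$ at some point $(t_0,x_0)$.

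Let $z=x_0-a(t_0)$. Then $|z|^2\geq S/2$ and $\eps t_0^2\leq S$, so $\eps|t_0|\leq|z|$. If $c_*$ is large, we get at $(t_0,x_0)$
$$|D_tf|\leq2|z|(2\Lambda+1)<2c|z|=c|\nabla f|.$$
Furthermore $|z|\leq\Lambda(1+|x_0|)$. By \eqref{acceleration} and \eqref{extra}, every ray through this point satisfies
$$\frac12\frac{d^2f}{dt^2}=|x'-a'|^2+z\cdot(x''-a'')-\eps\geq(c-2\Lambda)^2-Cc-3\Lambda^2-1>0,$$
provided that $c_*$ is large enough.

Since $U=0$ where $f>f(t_0,x_0)$, Proposition \ref{P:Hormander} shows that $U$ vanishes near $(t_0,x_0)$. This contradicts $(t_0,x_0)\in\supp U$.

\EMPH{Step 3. End of the proof}
The region $\{|x|>2\Lambda\}$ is contained in $\EEE$. Step 2 applies to it, with center $0$ and radius $2\Lambda$, since \eqref{extra} is then trivial. Thus $|x|\leq2\Lambda$ on $\supp U$, and \eqref{extra} holds for the original curve $a$. A second application of Step 2 gives $U=0$ in $\EEE$.\qed

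\end{document}
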